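\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{definition}{Definition}[section]
\newtheorem{notation}[definition]{Notation}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{exa}[definition]{Example}
\newenvironment{example}{\begin{exa}\rm}{\end{exa}}

\newcommand{\Sres}{\operatorname{Sres}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}

\begin{document}

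\title[Degree bounds for Hilbert's 17th problem]{Formulas in Roots and Degree Bounds for Hilbert's 17th Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a nonnegative polynomial of degree $d$ in $n$ variables is a sum of squares of rational functions of degree $d^{2^{O(n)}}$, and prove a bound of the same shape for the Positivstellensatz. The previous general bounds were towers of five exponentials. The proof rests on two formulas in roots for Hermite matrices, which remain valid, up to a controlled error, when the signature is replaced by a function that is only nearly invariant under congruence.
\end{abstract}

\maketitle

\section{Introduction}

Sylvester \cite{Syl1853} expressed subresultants in terms of roots in order to understand the auxiliary functions in Sturm's theorem. D'Andrea, Krick and Szanto \cite{DKS2013} took up the case of multiple roots, and general formulas were later found in \cite{DKSV2019,RS2020}. Identities of this kind have coefficients on one side and roots on the other, so they can turn an argument about real roots into an algebraic certificate. One of their most demanding uses has been in the quantitative form of Hilbert's 17th problem.

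\smallskip
Artin \cite{Art1927} proved that a nonnegative polynomial is a sum of squares of rational functions. More generally, the Positivstellensatz \cite{Kri1964,Ste1974} certifies by a polynomial identity that a system of inequalities has no real solution. These proofs do not bound the degrees. To our knowledge, the best general bounds are those of Lombardi, Perrucci and Roy \cite{LPR2020}, who improved on earlier primitive recursive ones. For a polynomial of degree $d$ in $n$ variables they obtain rational functions of degree at most
$$2^{2^{2^{d^{4^n}}}},$$
and they give a tower of the same height for the Positivstellensatz. Their proof computes the signature of a Hermite matrix in two ways, from subresultants and from the roots with their multiplicities. The roots have to be adjoined and later removed from the certificate, and this accounts for much of the tower.

Far better bounds are known in two variables \cite{Hil1893} and on curves \cite{BSV2019}. There are also bounds for positive definite forms that depend on the coefficients \cite{Rez1995}. In the other direction, there is a lower bound linear in $n$ for Hilbert's problem \cite{BGP2016}, and one exponential in $n$ for the Positivstellensatz \cite{GV2001}.

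\smallskip
Here we lower the tower from five exponentials to two. We prove the bound
$$d^{\,2^{O(n)}}$$
for Hilbert's 17th problem (Theorem~\ref{hilbert}), and the bound $(sd)^{2^{O(n)}}$ for the Positivstellensatz with $s$ polynomials (Theorem~\ref{psatz}). For each fixed number of variables the degrees are therefore \emph{polynomial} in $d$ and $s$. As in \cite{LPR2020}, the bounds do not depend on the coefficients, and the certificates are defined over the ordered field that contains the data, for instance over $\Q$. We do not reach a singly exponential bound, and we do not estimate the size of the coefficients in the certificates.

\smallskip
The method is as follows. If no certificate of degree $D$ exists, we construct a function on symmetric matrices that behaves like the signature at a real solution, except that it is invariant under congruence only up to an error of order $1/D$. We prove that two formulas in roots hold for every such function, with polynomially amplified error. These formulas eliminate one variable, and after $n$ steps they give a contradiction if $D$ is large. Exponentially many sign conditions still occur at each step. However, their errors are \emph{averaged}, whereas in a proof by cases the degrees of their certificates accumulate.

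\smallskip
Several ingredients are classical. Proposition~\ref{jumps} is a quantitative form of the reciprocity law that accompanies Milnor's exact sequence \cite{Mil1970}, \cite[Ch.~IX]{Lam2005}. Theorem~\ref{thom} is based on the encoding of real roots by Thom's lemma \cite{CR1988}, which is also used in \cite{LPR2020}, and the averages in its proof are normalized Pfister forms. Normalizing by the dimension of a nearly invariant subspace is familiar from the approximation of $L^2$-signatures \cite{LS2005}.

\smallskip
Section~\ref{uni} introduces approximate signatures, groups multiple roots by means of subresultants, and proves the two univariate formulas. Section~\ref{multi} carries out the elimination and derives the degree bounds.

\section{Univariate Case: Formulas in roots for approximate signatures}\label{uni}

\subsection{Notation}

Throughout, $K$ is an ordered field and $X_1,\dots,X_n$ are indeterminates. We let $F=K(x_1,\dots,x_n)$ be a field generated over $K$ by given elements $x_1,\dots,x_n$, which \emph{may be algebraically dependent}. No ordering of $F$ is assumed. For $r\ge0$ set
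$$V_r:=\{p(x_1,\dots,x_n):\ p\in K[X_1,\dots,X_n],\ \deg p\le r\}\subset F.$$
The \emph{degree} of a matrix $Q$ over $F$ is the least $r$ for which there is a nonzero $c\in V_r$ such that all the entries of $cQ$ lie in $V_r$.

\begin{definition}\label{defsig}
Let $\eps\ge0$. An \emph{$\eps$-signature} on $F$ is a function $\mu$ from nonsingular symmetric matrices over $F$ to $\R$ such that
\begin{enumerate}
\item[(S1)] $\mu(G\oplus G')=\mu(G)+\mu(G')$, and $\mu(cG)=\sign(c)\,\mu(G)$ for $c\in K\setminus\{0\}$;
\item[(S2)] $|\mu(Q^{T}GQ)-\mu(G)|\le\eps\,m\deg Q$ for $G$ of size $m$ and $Q\in GL_m(F)$.
\end{enumerate}
Nonzero elements of $F$ are regarded as $1\times1$ matrices, and we set $\mu(0):=0$.
\end{definition}

The signature with respect to an ordering of $F$ that extends that of $K$ is a $0$-signature. It will be important that the error in (S2) does not depend on the entries of $G$, and that it vanishes when $Q$ has entries in $K$.

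\begin{notation}
Fix an integer $\delta\ge2$ and an $\eps$-signature $\mu$. A matrix is \emph{small} if its dimensions and its degree are at most $\delta^{O(1)}$. A polynomial in $F[y]$ is small if its vector of coefficients is. For real numbers, $u\approx v$ means $|u-v|\le\eps\,\delta^{O(1)}$.
\end{notation}

All constants implied by $O(\cdot)$ in this paper are absolute. In particular they do not depend on $K$, $F$ or $n$. By (S2), two matrices that are congruent through a small matrix satisfy $\mu(G)\approx\mu(G')$. The constructions in the next lemma will be nested only a bounded number of times for each choice of $\delta$.

\begin{lemma}\label{small}
The following can be chosen small when the data are small.
\begin{enumerate}
\item Sums, products and direct sums of $\delta^{O(1)}$ matrices, and products of $\delta^{O(1)}$ polynomials.
\item The determinant and the inverse of a matrix, and bases of its kernel and of its image.
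\item The quotient, the remainder, the monic gcd and B\'ezout coefficients of two polynomials.
\item For $G$ nonsingular and symmetric, an invertible $Q$ such that $Q^TGQ$ is diagonal, with entries in $V_{\delta^{O(1)}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), multiply the denominators. Item (2) is Cramer's rule, which also gives quotients and remainders. If neither of $f,g$ divides the other and their gcd has degree $t$, then the gcd is the subresultant $\Sres_t(f,g)$ divided by its leading coefficient. The coefficients of $\Sres_t(f,g)$ and of its B\'ezout cofactors are minors of the Sylvester matrix \cite[Ch.~8]{BPR2006}. This gives (3).

For (4), the matrices $Q$ such that all leading principal minors of $Q^TGQ$ are nonzero form a nonempty Zariski open set. Since $K$ is infinite, one of them has entries in $K$. After this change of basis, Gram--Schmidt orthogonalization is performed by a triangular matrix whose entries are minors, up to sign. A final scaling clears the denominators.
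\end{proof}

\subsection{Subresultants and multiple roots}

The irreducible factors of a small polynomial need not be small, because $F$ is arbitrary. We use a coarser factorization, which only involves gcds.

\begin{notation}\label{classes}
Assume $n\ge1$. Set $F':=K(x_1,\dots,x_{n-1})$ and
$$\cF:=\{p(x_1,\dots,x_{n-1},y):\ p\in K[X_1,\dots,X_n],\ \deg p\le\delta\}\subset F'[y].$$
Two elements of an algebraic closure of $F$ are equivalent if they are roots of the same members of $\cF$. A \emph{class} is an equivalence class $\Gamma$ on which some nonzero member of $\cF$ vanishes. We choose such a member $a_\Gamma$ of least degree in $y$, and set
$$P_\Gamma:=\prod_{\alpha\in\Gamma}(y-\alpha).$$
\end{notation}

The set $\cF$ is a $K$-vector space closed under $d/dy$. Hence a nonzero $f\in\cF$ has the same multiplicity $m_\Gamma(f)$ at all the points of a class $\Gamma$. If $c$ is the leading coefficient of $f$, then
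\begin{equation}\label{fact}
f=c\prod_\Gamma P_\Gamma^{\,m_\Gamma(f)}.
\end{equation}
By minimality, the derivatives of $a_\Gamma$ of orders $1,\dots,\deg a_\Gamma$ vanish at no point of $\Gamma$.

\begin{lemma}\label{PG}
The polynomial $P_\Gamma$ belongs to $F'[y]$ and is small over $F'$, that is, with degrees measured in $x_1,\dots,x_{n-1}$.
\end{lemma}

\begin{proof}
For each root $\beta\notin\Gamma$ of $a_\Gamma$, choose $b_\beta\in\cF$ that either vanishes on $\Gamma$ and not at $\beta$, or vanishes at $\beta$ and nowhere on $\Gamma$. Since $K$ is infinite, some $K$-linear combination $u$ of the $b_\beta$ of the first kind is nonzero at all the corresponding $\beta$. Let $v$ be the product of the $b_\beta$ of the second kind. It has at most $\delta$ factors.

Then $\Gamma$ consists of the roots of $g:=\gcd(a_\Gamma,u)$ that are not roots of $v$, and these are simple roots of $g$. Thus $P_\Gamma=g/\gcd(g,v^\delta)$, and Lemma~\ref{small} applies.
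\end{proof}

\subsection{Hermite matrices}

Let $P\in F[y]$ be monic and squarefree of degree $m$, with roots $\alpha_1,\dots,\alpha_m$. The \emph{Hermite matrix} of $b\in F[y]/(P)$ is
$$H_P(b):=\Big(\sum_{l=1}^m b(\alpha_l)\,\alpha_l^{i+j}\Big)_{0\le i,j<m}.$$
It is the matrix of the form $(u,v)\mapsto\Tr(buv)$ on $F[y]/(P)$, and it is nonsingular exactly when $b$ is a unit. Its entries are universal polynomials in the coefficients of $P$ and $b$, of degree $O(m+\deg b)$. If $u$ is a small unit, multiplication by $u$ is a small change of basis, so
\begin{equation}\label{square}
\mu\big(H_P(bu^2)\big)\approx\mu\big(H_P(b)\big).
\end{equation}
When $P$ and $b$ have coefficients in a real closed field $R'$, the theorem of Hermite and Sylvester \cite[Ch.~4]{BPR2006} states that
\begin{equation}\label{hermite}
\text{signature of }H_P(b)=\sum_{\alpha\in R',\ P(\alpha)=0}\sign b(\alpha).
\end{equation}

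The sign of a real polynomial at a point is determined by its signs at infinity and its jumps at the roots of odd multiplicity. Our first formula is the counterpart of this fact for $\mu$. For $f\ne0$, let $f_\infty$ be the leading coefficient of $f$ if $\deg f$ is even, and $0$ otherwise.

\begin{proposition}\label{jumps}
Let $f\in\cF$ with $f(x_n)\ne0$. Then
$$\mu\big(f(x_n)\big)\approx\mu(f_\infty)+\sum_{\Gamma:\ m_\Gamma(f)\text{ odd}}\mu\Big(H_{P_\Gamma}\big((x_n-y)\,f^{(m_\Gamma(f))}\big)\Big).$$
\end{proposition}

\begin{proof}
By \eqref{fact} and Lemma~\ref{PG}, $f=f_1r^2$ with $f_1$ and $r$ small, where $f_1$ is $c$ times the product of the $P_\Gamma$ with $m_\Gamma(f)$ odd. The polynomial $b:=(x_n-y)f_1$ is squarefree, of degree $N:=\deg f_1+1$, and has leading coefficient $-c$. Let $G$ be the matrix of the form $\Tr(uv/b')$ on $F[y]/(b)$ in the monomial basis. We compute $\mu(G)$ in two ways.

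By Lagrange interpolation, $\Tr(y^i/b')$ equals $0$ for $i<N-1$ and $-1/c$ for $i=N-1$. Hence
$$G=\begin{pmatrix}0&0&M\\0&-1/c&*\\M^T&*&*\end{pmatrix},$$
where $M$ is invertible of size $\lfloor N/2\rfloor$, and the middle row and column are present only when $N$ is odd, that is, when $\deg f$ is even. Block row and column operations that use $M^{-1}$ remove the starred blocks and replace $M$ by the identity. These operations are small. The outer blocks then form a matrix congruent over $K$ to $I\oplus(-I)$. Therefore $\mu(G)\approx-\mu(f_\infty)$.

On the other hand, the Chinese remainder isomorphism has a small matrix, so
$$\mu(G)\approx\mu\big(1/b'(x_n)\big)+\sum_{\Gamma:\ m_\Gamma(f)\text{ odd}}\mu\big(H_{P_\Gamma}(1/b')\big).$$
Since $b'(x_n)=-f_1(x_n)$, the first term is $\approx-\mu(f(x_n))$. If $m:=m_\Gamma(f)=2k+1$, then modulo $P_\Gamma$ we have $b'\equiv(x_n-y)f_1'$ and $f^{(m)}/m!\equiv f_1'\,(r^{(k)}/k!)^2$. Thus
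$$(x_n-y)f^{(m)}\equiv m!\cdot\frac1{b'}\cdot\Big(\frac{b'\,r^{(k)}}{k!}\Big)^2\pmod{P_\Gamma}.$$
We conclude by \eqref{square} and (S1), as the sum has at most $\delta$ terms.
\end{proof}

\subsection{Separating the roots}

For $a\in F[y]$ of degree $e\ge1$ and $I\subset\{1,\dots,e\}$, set
$$a^{[I]}:=\prod_{k\in I}a^{(k)}.$$
Suppose for a moment that $a$ is real and that $\alpha,\beta$ are real roots of $a$ at which none of $a',\dots,a^{(e)}$ vanishes. By Thom's lemma, the average over $I$ of $\sign\big(a^{[I]}(\alpha)\,a^{[I]}(\beta)\big)$ is $1$ if $\alpha=\beta$ and $0$ otherwise. Our second formula is the counterpart of this orthogonality relation. It has $2^e$ terms, but its error is polynomial in $\delta$.

\begin{theorem}\label{thom}
Let $a,P,Q\in F[y]$ be small, with $P,Q$ monic and nonconstant, $Q\mid P\mid a$ and $e:=\deg a$. Assume that $P$ is coprime to $a',\dots,a^{(e)}$. Then, for every $w$ coprime to $Q$ and every $b$ coprime to $P$,
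$$\mu\big(H_Q(wb)\big)\approx2^{-e}\sum_{I\subset\{1,\dots,e\}}\mu\Big(H_Q\big(w\,a^{[I]}\big)\otimes H_P\big(b\,a^{[I]}\big)\Big).$$
\end{theorem}

The polynomial $P$ is squarefree, since it divides $a$ and is coprime to $a'$. So $\cA:=F[y,z]/(Q(y),P(z))$ is a product of fields. We call an element of $\cA$ small if its multiplication matrix in the monomial basis is small. By Lemma~\ref{small}, the restriction of such a multiplication to an ideal with a small basis again has a small matrix.

Put $h:=z-y$. Then
$$\cA=\Ann(h)\times\cB,\qquad\text{where }\cB:=h\cA.$$
The first factor is isomorphic to $F[y]/(Q)$, through $z\mapsto y$. The second corresponds to the pairs of distinct roots, and $h$ is a unit in it. Both factors have small bases, and the two idempotents are small. In $\cB$ consider the units
$$\rho_k:=a^{(k)}(z)/a^{(k)}(y),\qquad1\le k\le e.$$
Note that $\rho_e=1$. We first show that $0$ can be reached from the $\rho_k$ in few steps without subtracting.

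\begin{lemma}\label{list}
Assume $\cB\ne0$. There is a list $u_1,\dots,u_M$ of small elements of $\cB$, with $M=O(e^2)$, such that $u_k=\rho_k$ for $k\le e$, $u_M=0$, and for each $j>e$ one of the relations
$$u_j=u_p+u_q,\qquad u_j=u_pu_q,\qquad u_ju_p=u_q$$
holds with some $p,q<j$.
\end{lemma}

\begin{proof}
Since $\cB\ne0$, we have $e\ge2$. Expand in the Bernstein basis,
$$a(y+th)=\sum_{j=0}^e\beta_{0,j}\binom ej t^j(1-t)^{e-j},$$
and form the differences $\beta_{k+1,j}:=\beta_{k,j+1}-\beta_{k,j}$ for $0\le j<e-k$. Differentiating $k$ times at $t=0$ and $t=1$ gives
$$\beta_{k,0}=\frac{(e-k)!}{e!}\,h^ka^{(k)}(y),\qquad\beta_{k,e-k}=\frac{(e-k)!}{e!}\,h^ka^{(k)}(z).$$
For $1\le k\le e$ we can therefore define
$$\gamma_{k,j}:=\frac{\beta_{k,j}}{\beta_{k,0}},\qquad S_{k,j}:=\sum_{i=0}^{j-1}\gamma_{k,i},\qquad T_{k,j}:=\sum_{i=j}^{e-k}\gamma_{k,i}.$$
These elements are small, because each $\beta_{k,j}$ is a $\Q$-linear combination of the coefficients of $a(y+th)$. We have $\gamma_{k,0}=1$ and $\gamma_{k,e-k}=\rho_k$. For $0<j<e-k$,
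$$\beta_{k,j}-\beta_{k,0}=\beta_{k+1,0}\,S_{k+1,j},\qquad\beta_{k,e-k}-\beta_{k,j}=\beta_{k+1,0}\,T_{k+1,j}.$$
Eliminating $\beta_{k+1,0}$ and dividing by $\beta_{k,0}$, we get
\begin{equation}\label{row}
T_{k+1,0}\,\gamma_{k,j}=T_{k+1,j}+\rho_k\,S_{k+1,j}.
\end{equation}

Begin the list with $\rho_1,\dots,\rho_e$. For $k=e-1,\dots,1$ in turn, first append the elements
$$\rho_kS_{k+1,j},\qquad T_{k+1,j}+\rho_kS_{k+1,j},\qquad\gamma_{k,j}\qquad(0<j<e-k),$$
which is allowed by \eqref{row}. Then append the sums $S_{k,j}$ and $T_{k,j}$ that have at least two terms, adding one term at a time. The list ends with $T_{1,0}=(a(z)-a(y))/\beta_{1,0}=0$.
\end{proof}

\begin{example}
For $e=3$ we have $\gamma_{1,1}=(\rho_1+\rho_2)/(1+\rho_2)$, and $T_{1,0}=0$ reads
$$1+\frac{\rho_1+\rho_2}{1+\rho_2}+\rho_1=0.$$
So $\rho_1$ and $\rho_2$ cannot both be positive. At the roots $0$ and $1$ of $y(y-1)(y-3)$ they equal $-2/3$ and $1/4$.
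\end{example}

If we simply followed the list, the error could double at each step. To avoid this, we average again over each new element as soon as it appears.

\begin{proof}[Proof of Theorem~\ref{thom}]
The tensor product in the statement is the matrix of the trace form of $\cA$ with weight $w(y)b(z)a^{[I]}(y)a^{[I]}(z)$. The factors of $\cA$ are orthogonal for this form. The factor $\Ann(h)$ contributes
$$\mu\big(H_Q(wb\,(a^{[I]})^2)\big)\approx\mu\big(H_Q(wb)\big)$$
for each $I$. It remains to show that the contribution of $\cB$ is $\approx0$ on average.

Assume $\cB\neq0$ and split it according to the first element of the list that vanishes:
$$\cB=\prod_{j=e+1}^M\cB_j,\qquad\cB_j:=(u_1\cdots u_{j-1}\cB)\cap\Ann(u_j).$$
Each $\cB_j$ has a small basis, and there are $O(e^2)$ of them. So it suffices to treat one nonzero $\cB_j$. In it, $u_1,\dots,u_{j-1}$ are units and $u_j=0$. Hence the relation for $u_j$ must be a sum, and two of $u_1,\dots,u_{j-1}$ are opposite.

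For a unit $v\in\cB_j$, let $\nu(v)$ be the value of $\mu$ on the trace form of $\cB_j$ with weight $v$, in the chosen basis. Then $\nu(-v)=-\nu(v)$. Moreover, there is $\eta=\eps\delta^{O(1)}$ such that, for \emph{all} units $v$ and all $p,q,r<j$,
\begin{align}
|\nu(vu_p^2)-\nu(v)|&\le\eta,\label{n1}\\
|\nu(vu_p)+\nu(vu_q)-\nu(vu_r)-\nu(vu_pu_qu_r)|&\le\eta\quad\text{if }u_r=u_p+u_q.\label{n2}
\end{align}
Both follow from (S2). For \eqref{n2} we use the identity
$$u_p(Y-u_qZ)^2+u_q(Y+u_pZ)^2=u_rY^2+u_pu_qu_rZ^2,$$
in which the substitution is small and has the unit $u_r$ as determinant.

For $e\le i<j$ define
$$\nu_i(v):=2^{-i}\sum_{I\subset\{1,\dots,i\}}\nu\Big(v\prod_{p\in I}u_p\Big).$$
Being an average, $\nu_i$ is odd and satisfies \eqref{n2} with the same $\eta$. Pairing $I$ with $I\cup\{p\}$ and using \eqref{n1}, we obtain
\begin{equation}\label{n3}
|\nu_i(vu_p)-\nu_i(v)|\le\eta\qquad\text{for all units $v$ and all }p\le i.
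\end{equation}
Suppose that $r:=i+1<j$. We claim that $|\nu_i(vu_r)-\nu_i(v)|\le3\eta$.
\begin{itemize}
\item If $u_r=u_pu_q$, apply \eqref{n3} twice.
\item If $u_ru_p=u_q$, both $\nu_i(vu_r)$ and $\nu_i(v)$ are within $\eta$ of $\nu_i(vu_q)$.
\item If $u_r=u_p+u_q$, then $\nu_i(vu_p)+\nu_i(vu_q)$ is within $2\eta$ of $2\nu_i(v)$, and $\nu_i(vu_r)+\nu_i(vu_pu_qu_r)$ is within $2\eta$ of $2\nu_i(vu_r)$. Now use \eqref{n2}.
\end{itemize}
This proves the claim. Since $\nu_{i+1}(v)=\frac12\big(\nu_i(v)+\nu_i(vu_r)\big)$, it follows that $|\nu_{i+1}(v)-\nu_i(v)|\le2\eta$.

Finally take $p,q<j$ with $u_p=-u_q$. Then $\nu_{j-1}(vu_p)=-\nu_{j-1}(vu_q)$, so \eqref{n3} gives $|\nu_{j-1}(v)|\le\eta$. Summing over $i$, we get $|\nu_e(v)|\le2M\eta$ for every unit $v$. As
$$a^{[I]}(y)\,a^{[I]}(z)=a^{[I]}(y)^2\prod_{k\in I}\rho_k$$
and $a^{[I]}(y)$ is a small unit, the average contribution of $\cB_j$ is $\approx\nu_e\big(w(y)b(z)\big)\approx0$.
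\end{proof}

\section{Multivariate Case: Degree bounds for sums of squares}\label{multi}

\subsection{Notation}

Let $R$ be the real closure of $K$. By a real closed extension of $K$ we mean one whose ordering extends that of $K$. By the Tarski--Seidenberg principle, a system of sign conditions over $K$ that has no solution in $R^n$ has none over any such extension.

A \emph{weighted sum of squares} is a polynomial $\sum_j\omega_jv_j^2$ with $0<\omega_j\in K$ and $v_j\in K[X_1,\dots,X_n]$. When $K$ is real closed or $K=\Q$, it is an ordinary sum of squares.

\begin{definition}
A \emph{$\delta$-point} of $F=K(x_1,\dots,x_n)$ is a point $\xi$ with $n$ coordinates in a real closed extension of $K$ such that, for every $p\in K[X_1,\dots,X_n]$ of degree at most $\delta$,
$$p(\xi)=0\iff p(x_1,\dots,x_n)=0.$$
\end{definition}

Every $a\in V_\delta$ has a well-defined value $a(\xi)$ at a $\delta$-point, and so does every element of $F$ of degree at most $\delta/2$. Working with $\delta$-points, and not with orderings of $F$, will make our bounds independent of the relations among the $x_i$.

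\subsection{Linear relations among signs}

We now show that an $\eps$-signature nearly satisfies every linear relation that the true signs satisfy. The estimate depends on the total weight of the relation and not on its number of terms.

\begin{theorem}\label{stability}
There is an absolute integer constant $\kappa$ with the following property. Let $\delta\ge2$, $a_1,\dots,a_r\in V_\delta$ and $\lambda_1,\dots,\lambda_r\in\R$, and assume that
$$\sum_i\lambda_i\sign a_i(\xi)=0\quad\text{for every $\delta$-point $\xi$ of $F$.}$$
Then every $\eps$-signature $\mu$ on $F$ satisfies
$$\Big|\sum_i\lambda_i\,\mu(a_i)\Big|\le\eps\,\delta^{\kappa^n}\sum_i|\lambda_i|.$$
\end{theorem}

\begin{proof}
We use induction on $n$. For $n=0$ the empty tuple is a $\delta$-point, and $\mu(a_i)=\sign(a_i)\mu(1)$ by (S1), so the sum vanishes.

Let $n\ge1$ and keep Notation~\ref{classes}. We discard the $a_i$ that are zero and write $a_i=f_i(x_n)$ with $f_i\in\cF$.

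\smallskip\noindent
$\bullet$ \emph{Eliminating $x_n$.} We define elements $c_i\in F'$, a polynomial $w$ and, for each class $\Gamma$, a set of indices $J_\Gamma$, a divisor $Q_\Gamma$ of $P_\Gamma$, and polynomials $b_{\Gamma,i}\in\cF$ for $i\in J_\Gamma$. There are two cases.

\emph{Case A: $x_n$ belongs to a class.} For this class $\Gamma$, let $J_\Gamma$ contain all the indices, and set $Q_\Gamma:=y-x_n$ and $b_{\Gamma,i}:=f_i$. For the other classes let $J_\Gamma$ be empty. Set $w:=1$ and $c_i:=0$.

\emph{Case B: $x_n$ belongs to no class.} Let $J_\Gamma$ be the set of $i$ with $m_\Gamma(f_i)$ odd, and set
$$Q_\Gamma:=P_\Gamma,\qquad b_{\Gamma,i}:=f_i^{(m_\Gamma(f_i))},\qquad w:=x_n-y,\qquad c_i:=(f_i)_\infty.$$

In both cases $b_{\Gamma,i}$ is coprime to $P_\Gamma$ and $w$ is coprime to $Q_\Gamma$. For each $i$ we have
\begin{equation}\label{count}
\sum_{\Gamma:\ i\in J_\Gamma}|\Gamma|\le\delta
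\end{equation}
and
$$\mu(a_i)\approx\mu(c_i)+\sum_{\Gamma:\ i\in J_\Gamma}\mu\big(H_{Q_\Gamma}(w\,b_{\Gamma,i})\big).$$
The latter is an equality in Case A, and it is Proposition~\ref{jumps} in Case B.

Let $e_\Gamma:=\deg a_\Gamma$. For $I\subset\{1,\dots,e_\Gamma\}$ and $G$ nonsingular and symmetric over $F'$, set
$$\mu_{\Gamma,I}(G):=\mu\Big(H_{Q_\Gamma}\big(w\,a_\Gamma^{[I]}\big)\otimes G\Big).$$
The first factor has size at most $\delta$, so $\mu_{\Gamma,I}$ is a $\delta\eps$-signature on $F'$. The matrix $H_{P_\Gamma}(b_{\Gamma,i}\,a_\Gamma^{[I]})$ is small over $F'$. We diagonalize it over $F'$ by Lemma~\ref{small}(4), and call the diagonal entries $d_{\Gamma,I,i,l}$, for $1\le l\le|\Gamma|$. Theorem~\ref{thom} now yields
\begin{equation}\label{elim}
\mu(a_i)\approx\mu(c_i)+\sum_{\Gamma:\ i\in J_\Gamma}2^{-e_\Gamma}\sum_I\sum_{l=1}^{|\Gamma|}\mu_{\Gamma,I}(d_{\Gamma,I,i,l}).
\end{equation}

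\smallskip\noindent
$\bullet$ \emph{Specializing.} For each class $\Gamma$ and each $f\in\cF$, there is an identity $f=uP_\Gamma$ if $f$ vanishes on $\Gamma$, and an identity $uP_\Gamma+vf=1$ otherwise, with $u,v$ small over $F'$. Consider these identities together with the diagonalizations above. Once denominators are cleared, they become polynomial relations of degree $\delta^{O(1)}$ among $x_1,\dots,x_{n-1}$.

We can therefore fix an absolute integer $c\ge1$ such that, with $\delta':=\delta^c$, all these identities can be evaluated and remain true at every $\delta'$-point of $F'$. We take $c$ so large that, in addition, the $d_{\Gamma,I,i,l}$ are polynomials of degree at most $\delta'$ in $x_1,\dots,x_{n-1}$, and the error in \eqref{elim} is at most $\eps\delta'$.

Let $\xi$ be a $\delta'$-point of $F'$, with coordinates in a real closed field $R'$. Specialization at $\xi$ preserves the degree in $y$ of each nonzero $f\in\cF$. If $\alpha\in R'$ is a root of $P_\Gamma(\xi,y)$, the identities show that, for all $f\in\cF$,
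\begin{equation}\label{spec}
f(\xi,\alpha)=0\iff f\text{ vanishes on }\Gamma.
\end{equation}
Applied to the derivatives of a nonzero $f$, this shows that $f(\xi,y)$ has multiplicity $m_\Gamma(f)$ at $\alpha$. We claim that
\begin{equation}\label{newrel}
\sum_i\lambda_i\sign c_i(\xi)=0,\qquad\sum_{i\in J_\Gamma}\lambda_i\sign b_{\Gamma,i}(\xi,\alpha)=0
\end{equation}
for all such $\Gamma$ and $\alpha$.

In Case A the first relation is trivial, and only the class of $x_n$ matters for the second. For this class, \eqref{spec} says that $(\xi,\alpha)$ is a $\delta$-point of $F$. So the second relation is the hypothesis.

In Case B, a polynomial of degree at most $\delta$ vanishes at $(x_1,\dots,x_n)$ exactly when it gives the zero member of $\cF$. Hence $(\xi,t)$ is a $\delta$-point of $F$ whenever $t$ is transcendental over $R'$ in a real closed extension of $R'$. Let $\tau>0$ be infinitesimal over $R'$. Adding the hypotheses at $t=1/\tau$ and $t=-1/\tau$ gives the first relation. Subtracting those at $t=\alpha+\tau$ and $t=\alpha-\tau$ gives the second. This proves \eqref{newrel}.

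Multiply the second relation by $\sign a_\Gamma^{[I]}(\xi,\alpha)$ and sum over the roots $\alpha\in R'$ of $P_\Gamma(\xi,y)$. By \eqref{hermite} and the law of inertia,
\begin{equation}\label{newrel2}
\sum_{i\in J_\Gamma}\lambda_i\sum_{l=1}^{|\Gamma|}\sign d_{\Gamma,I,i,l}(\xi)=0.
\end{equation}

\smallskip\noindent
$\bullet$ \emph{Applying the induction hypothesis.} We use it on $F'$, with $\delta'$ in place of $\delta$. We apply it once to the first relation in \eqref{newrel} and the restriction of $\mu$, and once for each pair $(\Gamma,I)$ to \eqref{newrel2} and $\mu_{\Gamma,I}$. Set $\Lambda:=\sum_i|\lambda_i|$ and $B:=\delta^{c\kappa^{n-1}}$. From \eqref{elim} and \eqref{count},
\begin{align*}
\Big|\sum_i\lambda_i\mu(a_i)\Big|&\le\eps\delta^c\Lambda+\eps B\Lambda+\sum_\Gamma\delta\eps B\,|\Gamma|\sum_{i\in J_\Gamma}|\lambda_i|\\
&\le\eps\Lambda\,(\delta^c+B+\delta^2B)\ \le\ \eps\Lambda\,\delta^{3+c\kappa^{n-1}}.
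\end{align*}
The choice $\kappa:=c+3$ completes the induction.
\end{proof}

\subsection{Hilbert's 17th problem}

From now on $n\ge1$. We show that the absence of a certificate of low degree produces an approximate signature.

\begin{definition}
Nonzero elements $a_1,\dots,a_r\in F$ have a \emph{certificate of degree $D$} if there is a nonempty sum
$$\sum_j\omega_j\,a_{i_j}v_j^2=0\qquad\text{with }0<\omega_j\in K\text{ and }0\ne v_j\in V_D.$$
\end{definition}

\begin{lemma}\label{growth}
For $0\le t\le D$ and $D\geq1$, we have $\dim_KV_{D-t}\ge(1-nt/D)\dim_KV_D$.
\end{lemma}

\begin{proof}
Fix a graded monomial order and consider the standard monomials of the ideal of relations among the $x_i$. Those of degree at most $k$ give a basis of $V_k$. Homogenizing them with a variable $X_0$, we get a set $M_k$ of monomials of degree $k$ in $n+1$ variables, whose divisors of degree $k-1$ all lie in $M_{k-1}$. Thus
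$$k\,|M_k|=\sum_{v\in M_k}\sum_{i=0}^n\deg_{X_i}v\le\sum_{u\in M_{k-1}}\sum_{i=0}^n(\deg_{X_i}u+1)=(k+n)\,|M_{k-1}|.$$
It follows that
$$\frac{|M_{D-t}|}{|M_D|}\ge\prod_{k=D-t+1}^D\frac k{k+n}=\prod_{j=1}^n\Big(1-\frac t{D+j}\Big)\ge1-\frac{nt}D.\qedhere$$
\end{proof}

\begin{proposition}\label{exist}
Let $D\ge1$. If $a_1,\dots,a_r\in F\setminus\{0\}$ have no certificate of degree $D$, there is a $(2n/D)$-signature $\mu$ on $F$ with $\mu(a_1)=\dots=\mu(a_r)=1$.
\end{proposition}

For $K=\R$ there is a concrete model. Convex separation gives a linear form $\ell:F\to\R$ with $\ell(a_iv^2)>0$ for all $i$ and all nonzero $v\in V_D$. One can then take for $\mu(G)$ the signature of $v\mapsto\ell(v^TGv)$ on $V_D^m$, divided by $\dim V_D$. The following proof works over any ordered field.

\begin{proof}
Set $N:=\dim_KV_D$. For $G$ nonsingular and symmetric of size $m$, let $\iota(G)$ be the largest dimension of a $K$-subspace of $V_D^m$ on which the bilinear form $u^TGv$ vanishes identically. Set
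$$\theta(G):=m-2\iota(G)/N.$$
Then $\theta$ is subadditive for $\oplus$. It is unchanged by congruences over $K$ and by nonzero scalars of $K$.

An $F$-subspace of $F^m$ of dimension $k$ projects injectively onto some $k$ coordinates, so it meets $V_D^m$ in $K$-dimension at most $kN$. Hence two $K$-subspaces $U,U'\subset V_D^m$ that are orthogonal for a nonsingular form satisfy
\begin{equation}\label{orth}
\dim U+\dim U'\le mN.
\end{equation}
In particular $0\le\theta(G)\le m$.

We next prove that, for $G'$ nonsingular and symmetric of size $m'$,
\begin{equation}\label{cancel}
\theta\big(G\oplus G'\oplus(-G')\big)=\theta(G).
\end{equation}
The inequality $\le$ comes from the diagonal of $V_D^{m'}\times V_D^{m'}$. Conversely, let $L$ be a subspace on which the form on the left vanishes. Set
$$U:=\{v:(0,v,v)\in L\},\qquad U'\!:=\{v-v':(u,v,v')\in L\text{ for some }u\},$$
and let $L_0$ be the set of $u$ such that $(u,v,v)\in L$ for some $v$. Then $\dim L=\dim L_0+\dim U+\dim U'$. The form $G$ vanishes on $L_0$, and $U,U'$ are orthogonal for $G'$. By \eqref{orth}, $\dim L\le\iota(G)+m'N$, which gives \eqref{cancel}.

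Let $\cW$ be the set of nonsingular symmetric matrices over $F$, taken up to congruence over $K$ and up to summands $G'\oplus(-G')$. It is an abelian group under $\oplus$, in which $-G$ is the inverse of $G$. By \eqref{cancel}, $\theta$ is well defined on $\cW$. Put
$$\|G\|:=\inf_\pi\frac{\theta(\pi\otimes G)}{\text{size of }\pi},$$
where $\pi$ runs over the diagonal matrices with positive diagonal entries in $K$. Using $\pi\otimes\pi'$ we see that $\|\cdot\|$ is subadditive, and using $\pi\oplus\dots\oplus\pi$ that it is homogeneous under integer multiples. So it extends to a seminorm on $\cW\otimes\Q$.

Let $A:=\diag(a_1,\dots,a_r)$. The hypothesis says that $\iota(\pi\otimes A)=0$ for all $\pi$, so $\|A\|=r$. By the Hahn--Banach theorem there is a homomorphism $\mu:\cW\to\R$ with $\mu(A)=r$ and $|\mu(G)|\le\|G\|\le\theta(G)$ for all $G$. As $\mu(a_i)\le1$, every $\mu(a_i)$ equals $1$.

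For $0<c\in K$, the matrix $\diag(1,c)\otimes\big(cG\oplus(-G)\big)$ is zero in $\cW$. Hence $\mu(cG)=\mu(G)$, and (S1) follows.

For (S2), let $t:=\deg Q$ and take $0\ne c\in V_t$ such that $cQ$ has entries in $V_t$. If $t\le D$, the form $Q^TGQ\oplus(-G)$ vanishes on the subspace
$$\{(cv,\,cQv):\ v\in V_{D-t}^m\}\subset V_D^{2m}.$$
By Lemma~\ref{growth},
$$|\mu(Q^TGQ)-\mu(G)|\le\theta\big(Q^TGQ\oplus(-G)\big)\le2m-2m\,\frac{\dim V_{D-t}}N\le\frac{2n}D\,mt.$$
If $t>D$, the same bound follows from $\theta\le2m$.
\end{proof}

\begin{corollary}\label{cert}
Let $\delta\ge2$ and $r\ge1$. If $a_1,\dots,a_r\in V_\delta\setminus\{0\}$ satisfy $\sum_i\sign a_i(\xi)=0$ at every $\delta$-point of $F$, they have a certificate of degree $D:=2n\,\delta^{\kappa^n}+1$.
\end{corollary}

\begin{proof}
Otherwise Proposition~\ref{exist} and Theorem~\ref{stability} would give
$$r=\sum_i\mu(a_i)\le\frac{2n}D\,\delta^{\kappa^n}r<r.\qedhere$$
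\end{proof}

\begin{theorem}\label{hilbert}
Let $d\geq2$, and let $f\in K[X_1,\dots,X_n]$ have degree at most $d$ and be nonnegative on $R^n$. Then
$$f=\sum_j\omega_j\Big(\frac{p_j}q\Big)^2,$$
where $0<\omega_j\in K$, and $p_j$ and $q\ne0$ are polynomials over $K$ of degree at most
$$4n\,d^{\kappa^n}+2=d^{\,2^{O(n)}}.$$
\end{theorem}

\begin{proof}
Assume $f\ne0$, and take $F=K(X_1,\dots,X_n)$ and $\delta=d$. At a $d$-point $\xi$ we have $f(\xi)\ne0$, hence $f(\xi)>0$. So Corollary~\ref{cert} applies to $1$ and $-f$. It gives $\sigma_0=f\sigma_1$, where $\sigma_0,\sigma_1$ are weighted sums of squares of nonzero polynomials of degree at most $D$, and the two sums are not both empty.

A nonempty sum of this kind is a nonzero polynomial, so $\sigma_1\ne0$. Now $f=\sigma_0\sigma_1/\sigma_1^2$ has the required form.
\end{proof}

In particular, for fixed $n$, the nonnegativity of a real polynomial is equivalent to the feasibility of a semidefinite program of size polynomial in $d$, whose unknowns are the Gram matrices of $\sigma_0$ and $\sigma_1$.

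\subsection{The Positivstellensatz}

For polynomials $g_1,g_2,\dots$ and a set of indices $I$, write $g_I:=\prod_{i\in I}g_i$.

\begin{theorem}\label{psatz}
Let $d\ge2$. Consider polynomials $g_i,h_j,q_l\in K[X_1,\dots,X_n]$ of degree at most $d$, and let $s\ge1$ be their total number. Assume that the system
$$g_i\ge0,\qquad h_j=0,\qquad q_l\ne0\qquad\text{(for all $i,j,l$)}$$
has no solution in $R^n$. Then there is an identity
$$\Big(\prod_lq_l\Big)^{2N}+\sum_I\sigma_I\,g_I+\sum_jc_jh_j=0$$
in $K[X_1,\dots,X_n]$, where the $\sigma_I$ are weighted sums of squares and every summand has degree at most $(sd)^{2^{O(n)}}$.
\end{theorem}

We use two standard results over an algebraic closure $\overline K$ of $K$. The degree of an affine variety is the sum of the degrees of its irreducible components.
\begin{itemize}
\item The degree of an intersection is at most the product of the degrees, and a variety of degree $\Delta$ is the zero set of polynomials of degree at most $\Delta$ \cite{Hei1983}. If the variety is defined over $K$, these polynomials can be taken over $K$ by Galois descent.
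\item If $w,p_1,\dots,p_k$ have degree at most $L\ge3$ and $w$ vanishes at the common zeros of the $p_i$ in $\overline K^n$, then $w^N=\sum_ic_ip_i$ with $N\ge1$ and all $\deg(c_ip_i)$ at most $L^{O(n)}$ \cite{Kol1988}. If the data are defined over $K$, the $c_i$ can be taken over $K$ by linear algebra.
\end{itemize}

\begin{proof}
Assume first that the system is $g_1\ge0,\dots,g_s\ge0$. Let $\cT_B$ be the set of sums $\sum_I\sigma_Ig_I$ in which each summand has degree at most $B$. Then $\cT_B\cT_{B'}\subset\cT_{B+B'}$. We have to prove that $-1\in\cT_B$ for some $B=(sd)^{2^{O(n)}}$.

\smallskip\noindent
$\bullet$ \emph{A certificate modulo each prime.} Set $\delta:=sd$, take $D$ from Corollary~\ref{cert}, and put $D_0:=2D+2\delta$. We claim that for \emph{every} prime ideal $\mathfrak p$ of $K[X_1,\dots,X_n]$ there are polynomials $u,t$ with
\begin{equation}\label{modp}
u\notin\mathfrak p,\qquad\deg u^2\le D_0,\qquad t\in\cT_{D_0},\qquad u^2+t\in\mathfrak p.
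\end{equation}

Let $F$ be the fraction field of $K[X_1,\dots,X_n]/\mathfrak p$, and let $J:=\{i:g_i\notin\mathfrak p\}$. At a $\delta$-point $\xi$ of $F$, the $g_i$ with $i\notin J$ vanish, so some $g_i$ with $i\in J$ is negative. Hence
$$\sum_{I\subset J}\sign g_I(\xi)=\prod_{i\in J}\big(1+\sign g_i(\xi)\big)=0.$$
Corollary~\ref{cert} gives a nonempty sum $\sum_j\omega_jg_{I_j}v_j^2\in\mathfrak p$, with $I_j\subset J$, $v_j\notin\mathfrak p$ and $\deg v_j\le D$. Multiplying it by $g_{I_1}/\omega_1$, we get \eqref{modp} with $u:=g_{I_1}v_1$.

\smallskip\noindent
$\bullet$ \emph{Lowering the dimension.} We construct sums of squares $p_1,p_2,\dots$ such that the zero set $Z_k\subset\overline K^n$ of $p_1,\dots,p_k$ has dimension at most $n-k$. We start from $Z_0=\overline K^n$.

Suppose that $Z_k$ is nonempty, of degree $\Delta_k$, and let $Y_1,\dots,Y_m$ be its irreducible components over $K$. Take $u_j,t_j$ as in \eqref{modp} for the ideal of $Y_j$. Take also a polynomial $r_j$ over $K$, of degree at most $\Delta_k$, that vanishes on the $Y_i$ with $i\ne j$ and not identically on $Y_j$. Set
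$$p_{k+1}:=\sum_jr_j^2u_j^2,\qquad t'_{k+1}:=\sum_jr_j^2t_j.$$
Then $p_{k+1}$ vanishes identically on no $Y_j$, so $\dim Z_{k+1}<\dim Z_k$. Moreover $p_{k+1}+t'_{k+1}$ vanishes on $Z_k$.

Both $p_{k+1}$ and $t'_{k+1}$ belong to $\cT_{3D_0\Delta_k}$. Hence $\Delta_{k+1}\le3D_0\Delta_k^2$, and so $3D_0\Delta_k\le(3D_0)^{2^k}$. We reach $Z_{k_0}=\emptyset$ for some $k_0\le n+1$, and all the $p_k,t'_k$ belong to $\cT_L$, where
$$L:=(3D_0)^{2^n}=(sd)^{2^{O(n)}}.$$

\smallskip\noindent
$\bullet$ \emph{Removing the $p_k$.} Let $\cI_{k,B}$ be the set of sums $\sum_{i\le k}c_ip_i$ with all $\deg(c_ip_i)\le B$. By the effective Nullstellensatz, $-1\in\cI_{k_0,B}$ for some $B=L^{O(n)}$.

Suppose that $-1\in\cT_B+\cI_{k+1,B}$, and write
$$1+t+v=c\,p_{k+1},\qquad t\in\cT_B,\quad v\in\cI_{k,B},\quad\deg(c\,p_{k+1})\le B.$$
The polynomial $w:=p_{k+1}+t'_{k+1}$ vanishes on $Z_k$. So $w^{2N}\in\cI_{k,L^{O(n)}}$ for some $1\le N\le L^{O(n)}$. Expanding the power, we have $w^{2N}=p_{k+1}^{2N}+t''$ with $t''\in\cT_{2NL}$. Therefore
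$$(1+t+v)^{2N}+c^{2N}t''-c^{2N}w^{2N}=0.$$
Since $(1+t+v)^{2N}\in1+\cT_{2NB}+\cI_{k,2NB}$, we get $-1\in\cT_{B'}+\cI_{k,B'}$ with $B'=L^{O(n)}B$. After at most $n+1$ steps we arrive at $k=0$. Thus $-1\in\cT_B$ with $B=L^{O(n^2)}=(sd)^{2^{O(n)}}$.

\smallskip\noindent
$\bullet$ \emph{The general system.} Let $q:=\prod_lq_l$. If $q=0$ there is nothing to prove. Otherwise introduce a variable $X_0$, and apply the above to the at most $2s+2$ inequalities
$$g_i\ge0,\qquad\pm h_j\ge0,\qquad\pm(1-X_0q)\ge0,$$
which have degree at most $sd+1$. We obtain an identity of degree $B=(sd)^{2^{O(n)}}$. Substitute $X_0=1/q$ and multiply by $q^{2B}$. The terms that contain a factor $\pm(1-X_0q)$ disappear. The remaining terms that contain a factor $\pm h_j$ form $\sum_jc_jh_j$, and the others form $q^{2B}+\sum_I\sigma_Ig_I$. All the degrees are $O(sdB)$.
\end{proof}

Replacing a family of equations by the sum of their squares, we obtain a real Nullstellensatz whose bound does not depend on the number of equations.

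\begin{corollary}
Let $d\ge2$, and let $q,h_1,\dots,h_m\in K[X_1,\dots,X_n]$ have degree at most $d$. If $q$ vanishes at the common zeros of the $h_j$ in $R^n$, then
$$q^{2N}+\sigma=\sum_jc_jh_j,$$
where $\sigma$ is a weighted sum of squares and every summand has degree at most $d^{\,2^{O(n)}}$.
\end{corollary}

\end{document}
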